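\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbf F}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\dR}{H^1_{\mathrm{dR}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pent}{\mathrm{Pent}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}

\title{Producing maximal curves of genus up to eight}
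\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and let $3\le g\le 8$. We prove that the Hasse--Weil bound is attained by a smooth curve of genus $g$ over $\FF_{p^{2n}}$ as soon as $n$ exceeds a constant which does not depend on $p$. Eight is the largest genus in which the supersingular locus of the moduli space of curves has non-negative expected dimension. The curves lie in supersingular families which we construct, with control over their fields of definition, by smoothing a chain of elliptic curves in the direction of a nilpotent tridiagonal matrix.

2020 MSC primary: 11G20, 14G15, 14H10, 14H40. Secondary: 11G10, 14L05.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $C$ be a smooth, projective, geometrically irreducible curve of genus $g$ over $\FF_q$. The Hasse--Weil bound states that $\#C(\FF_q)\le q+1+2g\sqrt q$, and $C$ is \emph{maximal} if equality holds. For $g\geq 1$, this means that $q=p^{2n}$ is a square and that the Frobenius endomorphism of $\Jac(C)$ is $-p^n$. In particular, a maximal curve is \emph{supersingular}: every slope of its Newton polygon is $1/2$.

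Let $N_q(g)$ be the largest number of points on a curve of genus $g$ over $\FF_q$. Serre asked whether, for fixed $g$, it stays within a bounded distance of the Hasse--Weil bound \cite[Section 4.3]{Ser}; see also \cite{BHLR}. For square $q$, the best possible answer is that maximal curves exist. This is a refinement of the question, studied by Booher and Pries \cite{BP}, of whether there is a supersingular curve of genus $g$ in characteristic $p$. The following results are in the literature:
\begin{enumerate}
\item for $g=1,2$, maximal curves exist for all large square $q$, by Deuring and Serre, see \cite{Ser};
\item for $g=3$, they exist when $p$ and $n$ are odd, by Ibukiyama \cite{Ibu};
\item for $g=4$, supersingular curves exist for all $p$, by Kudo, Harashita, and Senda \cite{KHS};
\item for $g=5$, supersingular curves exist for $p\equiv 3\bmod 4$, by \cite{BP};
\item for $g=5,6$, supersingular curves exist for all $p$, by Ray, as reported in \cite[Section 1]{Kud}.
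\end{enumerate}
In characteristic two there are supersingular curves of every genus \cite{GV}. We work with odd $p$.

The supersingular locus in the moduli space $\cA_g$ of principally polarized abelian varieties has dimension $\lfloor g^2/4\rfloor$ \cite[Section 4.9]{LO}. Its codimension, and the expected dimension of its preimage in $\cM_g$, are
\[
c(g)=g(g+1)/2-\lfloor g^2/4\rfloor \qquad\text{and}\qquad d(g)=3g-3-c(g).
\]
For $g=3,\dots,8$, the values of $d(g)$ are $2,3,3,3,2,1$, and $d(g)<0$ for $g\ge 9$. Our main result covers the whole range in which $d(g)$ is non-negative.

\begin{theorem}\label{Tmain}
There are absolute constants $n_0$ and $\gamma>0$ with the following property. Let $p$ be an odd prime, let $3\le g\le 8$, and let $q=p^{2n}$ with $n\ge n_0$. Then
\[
N_q(g)=q+1+2g\sqrt q.
\]
In fact, there are at least $\gamma\, q^{d(g)}$ maximal curves of genus $g$ over $\FF_q$ which are pairwise non-isomorphic over $\overline{\FF}_p$.
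\end{theorem}

\begin{corollary}\label{Cmain}
For every odd prime $p$, there are smooth supersingular curves of genus seven and eight in characteristic $p$, defined over an extension of $\FF_p$ whose degree does not depend on $p$.
\end{corollary}

\subsection{Fields of Definition}
A supersingular curve over $\overline{\FF}_p$ says little about a given field $\FF_q$. Even a positive-dimensional family does not suffice, for two reasons. First, Frobenius may permute its irreducible components without fixing any. Second, the quadratic twist of a non-hyperelliptic Jacobian is not a Jacobian, so the family may give the eigenvalue $+p^n$ and never $-p^n$.

We therefore construct two geometrically irreducible families. One is defined over $\FF_{p^2}$ and handles odd $n$. The other is defined over $\FF_{p^4}$, has $-1$ in its geometric monodromy group, and handles even $n$. In Section~\ref{Spoints}, we deduce Theorem~\ref{Tmain} from these families and a degree bound which is polynomial in $p$.

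\subsection{The Construction}
We start from a chain of $g$ copies of a supersingular elliptic curve $E$. In Section~\ref{Scriterion}, we find coordinates near $E^g$ in which certain branches of the supersingular locus are linear up to third order. In Section~\ref{Sconstruction}, we expand the period matrix of a smoothing of the chain in these coordinates. Its leading term is a tridiagonal matrix $T$, and the positions of the nodes control the next diagonal. The problem is thereby reduced to finding a nilpotent $T$ whose branch is transverse to the space of pentadiagonal matrices. In Section~\ref{Smatrices}, we write down such a matrix for every odd $p$ and every $3\le g\le 8$. All of the calculations can be checked by hand.

\subsection{Scope}
We do not settle the existence of supersingular curves in any genus $g\ge 9$. We also obtain nothing for non-square $q$ or for small $n$, and we have not computed $n_0$. Section~\ref{Srationale} discusses these limits.

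\subsection{Relation to Previous Work}
The supersingular curves in \cite{KHS,BP,Kud} are Klein-four covers of the line, found by solving equations in Hasse--Witt matrices. Examples of maximal curves of genus $4$, $5$, and $6$ have likewise come from curves with automorphisms, under conditions on $p$; see \cite{Oha} for recent computations of superspecial curves. Our construction imposes no automorphisms on the smooth curves.

Pries \cite{Pri} used singular curves and a dimension count to obtain supersingular curves of genus four. As explained in \cite[Section 5]{BP}, such counts are complicated by excess families of singular curves. We avoid these by exhibiting the smoothing directly.

Several ingredients are borrowed. Describing supersingular deformations by flags and by nilpotent symmetric matrices goes back to Oda and Oort, Li and Oort \cite{LO}, and Harashita \cite{Har}. Our coordinates are truncations of a period map of the kind studied by Gross and Hopkins \cite{GH}. The expansion of periods at a separating node is due to Fay \cite{Fay}, and tridiagonal matrices appear in this context in the work of Shepherd-Barron \cite{SB}.

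\section{A Local Criterion for Supersingularity}\label{Scriterion}

Throughout, $p$ is odd and $3\le g\le 8$. Let $k=\FF_{p^2}$, let $W$ be its ring of Witt vectors, and let $K=W[1/p]$. A bar over an element of $k$ or $W$ denotes its Galois conjugate.

\subsection{Period Coordinates}

\begin{notation}\label{NE}
Fix an elliptic curve $E:y^2=f(x)$ over $k$, with origin $O$, whose Frobenius endomorphism is $-p$. Then $E$ is supersingular, all its endomorphisms are defined over $k$, and $E(k)=E[p+1]$. Fix a point $P\in E(k)$ with $P\ne O$. Since $p+1$ is even and at least $4$, we are free to take either $2P=O$ or $2P\neq O$.
\end{notation}

For an elliptic curve over any affine base, we identify $\dR$ with $H^0(\Omega^1(2O))$. This is possible because the de Rham complex is quasi-isomorphic to $\mathcal O(O)\to\Omega^1(2O)$.

\begin{lemma}\label{Llift}
There are a lift $\tilde E$ of $E$ to $W$, an action of $W$ on $G=\tilde E[p^\infty]$, and a symplectic basis $\omega,\lambda$ of $\dR(\tilde E/W)$ such that:
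\begin{enumerate}[(i)]
\item $\omega$ spans the Hodge line, and $a\in W$ multiplies $\omega$ by $a$ and $\lambda$ by $\bar a$;
\item the reduction of $\lambda$ modulo $p$ is a multiple of $(x-x(P))\,dx/y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\End(E[p^\infty])$ is the maximal order $W[\Pi]$ of the quaternion division algebra over $\mathbf Q_p$. The subring $W$ has two eigenlines in $\dR(E/k)$, with conjugate characters, and one of them is the Hodge line. The uniformizer $\Pi$ acts as a non-zero nilpotent map whose kernel and image are the Hodge line. So the units $1+a\Pi$ permute the $p^2$ complements of the Hodge line transitively. After conjugating the embedding of $W$ by such a unit, we may assume that the second eigenline is the line in (ii).

The eigenline decomposition lifts to the Dieudonn\'e module. By the theorems of Grothendieck--Messing and Serre--Tate \cite[Chapter V]{Mes}, the eigenline lifting the Hodge line defines a lift $\tilde E$, and $W$ acts on its $p$-divisible group. Composing the action with conjugation if necessary gives (i).
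\end{proof}

\begin{notation}\label{Nperiod}
Let $H=\dR(\tilde E^g/W)$, with the basis $\omega_1,\dots,\omega_g,\lambda_1,\dots,\lambda_g$ coming from the factors. Let $A$ be the universal deformation ring over $W$ of $E^g$ with its product polarization. Let $J\subset A$ be the ideal of the lift $\tilde E^g$, and let $\hat A$ be the $J$-adic completion of $A[1/p]$, a power series ring over $K$.

The Gauss--Manin connection $\nabla$ identifies the de Rham cohomology over $\hat A$ with $H\otimes\hat A$. The Hodge bundle then has a unique basis of the form
\[
\Omega_i=\omega_i+\sum_j\pi_{ij}\lambda_j ,
\]
and the \emph{period matrix} $\pi=(\pi_{ij})$ is symmetric with entries in $J\hat A$. The group $\Gamma=\{\pm1\}^g$ acts on $\tilde E^g$, hence on $A$. Write $\chi_i$ for its $i$th coordinate character. Then $\Gamma$ acts on $\pi_{ij}$ by $\chi_i\chi_j$.
\end{notation}

\begin{lemma}\label{Lintegral}
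There is a symmetric matrix $\tau=(\tau_{ij})$ with entries in $J$ such that $\tau\equiv\pi \bmod J^4\hat A$ and $\Gamma$ acts on $\tau_{ij}$ by $\chi_i\chi_j$. Moreover, $A=W[[\tau_{ij}:i\le j]]$.
\end{lemma}

\begin{proof}
Choose coordinates $x_1,x_2,\dots$ on $A$ which generate $J$. By Taylor's formula, a section $\xi$ of the Hodge bundle over $A$ corresponds to the element $\sum_{\mathbf m}(\nabla^{\mathbf m}\xi)(0)\,x^{\mathbf m}/\mathbf m!$ of $H\otimes\hat A$. We claim that the terms of degree at most $3$ are integral. The only terms in doubt are $(\nabla_j^3\xi)(0)\,x_j^3/6$ when $p=3$.

Modulo $3$, the operator $\nabla_j^3$ is the $p$-curvature in the direction $\partial/\partial x_j$, so it is linear. It kills the image of Frobenius on $\dR$, because Frobenius is horizontal and a Frobenius pullback has $p$-curvature zero \cite[Section 5]{Kat}. Since $E$ is supersingular, the fiber of this image at the closed point is the Hodge subspace. Thus $(\nabla_j^3\xi)(0)$ is divisible by $3$, proving the claim.

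It follows that $\pi_{ij}$ is congruent modulo $J^4$ to an element of $J$. Let $\tau_{ij}$ be the projection of this element to the $\chi_i\chi_j$-eigenspace. The last statement is the Kodaira--Spencer isomorphism.
\end{proof}

\subsection{Smooth Branches of the Supersingular Locus}
Give $k^g$ and $W^g$ the Hermitian form $h(x,y)=\sum x_i\bar y_i$. Let $\Sym$ be the space of symmetric $g\times g$ matrices over $k$. For a symmetric matrix $X$, put $\varphi_X(x)=X\bar x$. This identifies $\Sym$ with the space of conjugate-linear maps $\varphi$ of $k^g$ which are \emph{self-adjoint}, in the sense that $h(\varphi x,y)=h(\varphi y,x)$.

\begin{definition}
A complete flag $0=L_0\subset L_1\subset\dots\subset L_g=k^g$ is \emph{self-dual} if $L_i^\perp=L_{g-i}$ for all $i$. For such a flag, let
\[
\fn=\{X\in\Sym:\varphi_X(L_i)\subset L_{i-1}\text{ for all } i\}.
\]
\end{definition}

The condition says that $h(\varphi_Xx,y)=0$ on $L_i\times L_j$ whenever $i+j\le g+1$. So $\fn$ has dimension $\lfloor g^2/4\rfloor$, and it is cut out by $c=c(g)$ independent linear forms $\ell_1,\dots,\ell_c$.

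\begin{proposition}\label{Pbranch}
For every self-dual flag there are $f_1,\dots,f_c\in A/pA=k[[\tau]]$, with $f_a\equiv\ell_a(\tau)\bmod(\tau)^4$, such that over $k[[\tau]]/(f_1,\dots,f_c)$ the universal $p$-divisible group is an iterated extension of copies of $E[p^\infty]$. In particular, all of its fibers over this ring are supersingular.
\end{proposition}

\begin{proof}
By Hensel's lemma, lift the flag to a self-dual flag of direct summands of $W^g$, still written $L_i$. The same conditions define a direct summand $\fn_W$ lifting $\fn$; lift the $\ell_a$ to its equations.

A vector $x\in W^g$ defines a map $G\to G^g$, which pulls $\omega_j$ back to $x_j\omega$ and $\lambda_j$ back to $\bar x_j\lambda$. Let $G_i=L_i\otimes_WG\subset G^g$, so $G_i/G_{i-1}\cong G$. The kernel of restriction from $H$ to $G_i$ is
\[
H^i=\Big\{\sum_j\bar y_j\omega_j+\sum_j y'_j\lambda_j\ :\ y,y'\in L_{g-i}\Big\}.
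\]
This filtration is self-dual for the symplectic form. Over a local $W$-algebra $B$, call a Lagrangian in $H\otimes B$ \emph{adapted} if it meets each $H^i\otimes B$ in a direct summand and induces on each graded piece the same line as the span of the $\omega_j$ does. An adapted Lagrangian is complementary to the span of the $\lambda_j$, as one sees on graded pieces. By the formula for $H^i$, the adapted Lagrangians are therefore exactly the spans of vectors $\omega_i+\sum_jX_{ij}\lambda_j$ with $X\in\fn_W\otimes B$.

By a \emph{filtered deformation} over $B$ we mean a polarized deformation of $E^g[p^\infty]$, with a self-dual lift of the filtration by the reductions of the $G_i$, whose graded pieces are the constant deformations $(G_i/G_{i-1})_B$. Let $B'\to B$ be a square-zero extension. The value on $B'$ of the Dieudonn\'e crystal of a filtered deformation is a symplectic module with a self-dual filtration. By splitting the filtration, identify it with $H\otimes B'$, compatibly with the form, the filtration, and the graded pieces. By Grothendieck--Messing theory, lifts of the filtered deformation to $B'$ correspond to adapted Lagrangians lifting its Hodge filtration. Such lifts exist, since $\fn_W\otimes B'\to\fn_W\otimes B$ is surjective.

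Let $X_1,X_2,\dots$ be a basis of $\fn_W$, and let $y_1,y_2,\dots$ be corresponding variables. Starting from $G^g$ over $W$, the matrix $\sum y_aX_a$ defines a filtered deformation over $W[y]/(y)^2$. Lifting successively modulo powers of $(y)$ gives one over $W[[y]]$. By the Serre--Tate theorem it comes from a map $A\to W[[y]]$. This map sends $J$ onto $(y)$, by our choice of the first step.

Over $W[[y]]$, the filtration on de Rham cohomology is horizontal and its graded pieces are constant. So over $K[[y]]$ the Hodge bundle is an adapted Lagrangian in the horizontal trivialization. In other words, $\ell_a(\pi)$ maps to $0$. By Lemma~\ref{Lintegral}, $\ell_a(\tau)$ maps into $(y)^4$. Subtracting an element of $J^4$ gives an element $f_a$ of the kernel. The ring $A/(f_1,\dots,f_c)$ is a power series ring over $W$ of the same dimension as $W[[y]]$, so the two are equal. Now reduce modulo $p$.
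\end{proof}

\section{Construction of the Supersingular Families}\label{Sconstruction}

\subsection{Periods Near a Chain of Elliptic Curves}

\begin{notation}\label{Nchain}
Let $C_0$ be the stable curve over $k$ formed from $g$ copies of $E$ by gluing $P$ on the $i$th copy to $O$ on the next, for $1\le i<g$. Lift $P$ to $\tilde P\in\tilde E(W)$, with $2\tilde P=O$ if $2P=O$. The same gluing gives a lift $\tilde C_0$ with Jacobian $\tilde E^g$.

The universal deformation ring $R$ of $C_0$ over $W$ is a power series ring in $3g-3$ variables, which we take to vanish at $\tilde C_0$. Among them are equations $s_1,\dots,s_{g-1}$ for the loci where the nodes persist. Along $s=0$, the curve is a chain of elliptic curves $E_i$ glued at points $P_i$. The remaining variables are a parameter for each $E_i$, and a parameter $z_i$ for the position of $P_i$ when $2\le i\le g-1$. Let $I$ be the ideal generated by all the variables other than the $z_i$.

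The Torelli map $A\to R$ sends $J$ into $I$. We use the same letters for elements and their images, and put $u_i=\tau_{ii}$ and $t_i=\tau_{i,i+1}$. Let $\hat R$ be the power series ring over $K$ in the variables of $R$.
\end{notation}

Along $s=0$, the form $\Omega_i$ is a regular differential on $E_i$. Let $\eta_i\in H^0(E_i,\Omega^1(2O))$ represent the horizontal class $\lambda_i$, and put $\rho_i=(\eta_i/\Omega_i)(P_i)\in\hat R/(s)$ for $2\le i\le g-1$.

\begin{lemma}\label{Lfay}
For $i<j$, we have $\pi_{ij}=s_i\cdots s_{j-1}\varpi_{ij}$ with $\varpi_{ij}\in\hat R$. The constant term of $\varpi_{i,i+1}$ lies in $W^\times$, and for $j\ge i+2$,
\[
\varpi_{ij}\equiv\varpi_{i,j-1}\,\rho_{j-1}\,\varpi_{j-1,j}\bmod (s).
\]
\end{lemma}

\begin{proof}
Embed $K$ in $\mathbf C$ and use the analytic deformation of $\tilde C_0$. The divisibility and the congruence are unaffected by multiplying the $s_i$ by units, so we may assume that the $i$th node is smoothed as $xy=s_i$. Here $x$ is a coordinate at $P_i$ and $y$ is a coordinate at the origin of $E_{i+1}$. If $x$ and $y$ agree to first order with local parameters defined over $W$, then the required units have constant terms in $W^\times$. Since the node is separating, a relative holomorphic differential has the shape
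\begin{equation}\label{Eneck}
\sum_{m\ge1}a_mx^{m-1}dx+\sum_{m\ge1}a'_my^{m-1}dy,
\end{equation}
with coefficients holomorphic on the base. Note that $x^{m-1}dx=-s_i^m\,dy/y^{m+1}$.

If $s_l=0$ for some $i\le l<j$, then the Jacobian splits and $\Omega_i$ vanishes on the $j$th piece of the curve. So on that piece $\Omega_i=s_i\cdots s_{j-1}\xi_{ij}$. Its cohomology class there is $\pi_{ij}\lambda_j$, which gives the divisibility of $\pi_{ij}$. Put $\xi_{ii}=\Omega_i$.

Now set $s=0$. By \eqref{Eneck}, for $j>i$ the differential $\xi_{ij}$ on $E_j$ is regular away from the origin, where its polar part is $-(\xi_{i,j-1}/dx)(P_{j-1})\,dy/y^2$. Its class is $\varpi_{ij}\lambda_j$, so $\xi_{ij}=\varpi_{ij}\eta_j$. Writing $e_j\,dy/y^2$ for the polar part of $\eta_j$, we get
\[
\varpi_{ij}\,e_j=-(\xi_{i,j-1}/dx)(P_{j-1}).
\]
Dividing this by the same equation for $\varpi_{j-1,j}$ gives the congruence. At $\tilde C_0$, both $e_{i+1}$ and $(\Omega_i/dx)(P_i)$ lie in $W^\times$, because $\omega,\lambda$ is a $W$-basis of $H^0(\tilde E,\Omega^1(2O))$. This gives the statement about $\varpi_{i,i+1}$.
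\end{proof}

When $2P=O$, negation on any one component fixes the nodes. So $\Gamma$ acts on $\tilde C_0$ and on $R$, compatibly with its action on $A$.

\begin{proposition}\label{Pexpansion}
We have $R=W[[u,t,z]]$ and $I=(u,t)$, and $t_i$ is congruent modulo $I^4$ to a unit times $s_i$. There are $b_2,\dots,b_{g-1}\in R$ such that, for $j\ge i+2$,
\begin{equation}\label{Eexpansion}
\tau_{ij}\equiv t_i\cdots t_{j-1}\,b_{i+1}\cdots b_{j-1}\bmod I^4 .
\end{equation}
Their reductions modulo $p$ have the following form, with $\kappa_i,\kappa_i'\in k^\times$.
\begin{enumerate}[(a)]
\item If $2P\ne O$, then $b_i\equiv\kappa_iz_i\bmod (z_i^2)+I$.
\item If $2P=O$, we may assume that $\Gamma$ fixes $b_i$ and acts on $z_i$ by $\chi_i$. Give $z$ weight $1$ and give $u,t$ weight $2$. Then $b_i=\kappa_iz_i^2+\kappa'_iu_i+(\text{terms of weight at least }3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
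By Lemma~\ref{Lintegral}, $\pi_{ij}\equiv\tau_{ij}\bmod I^4\hat R$. So $\varpi_{i,i+1}$ is integral modulo $I^3$, and $\varpi_{i-1,i+1}$ is integral modulo $I^2$. Lemma~\ref{Lfay} now gives the statement about $t_i$. Along $s=0$, the function $\pi_{ii}$ is the period of $E_i$, so $u_i$ is a parameter for $E_i$ to first order. Hence $u,t$ generate $I/I^2$, and the first sentence follows.

Choose $b_i\in R$ congruent modulo $I^2$ to
\begin{equation}\label{Eratio}
\frac{\pi_{i-1,i+1}}{\pi_{i-1,i}\,\pi_{i,i+1}}=\frac{\varpi_{i-1,i+1}}{\varpi_{i-1,i}\,\varpi_{i,i+1}}\in\hat R.
\end{equation}
This ratio is congruent to $\rho_i$ modulo $(s)$. Then \eqref{Eexpansion} holds by definition for $j=i+2$, and by Lemma~\ref{Lfay} for larger $j$.

Modulo $I$, each $E_i$ is $\tilde E$. By Lemma~\ref{Llift}(ii), $b_i$ is congruent modulo $(p)+I$ to a non-zero constant times $x(P_i)-x(P)$. This vanishes to order $1$ in $z_i$ if $2P\neq O$, and to order $2$ if $2P=O$. In particular (a) holds.

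Suppose $2P=O$. The ratio \eqref{Eratio} is fixed by $\Gamma$, so by averaging we may choose $b_i$ and $z_i$ as stated. The only non-constant $\Gamma$-invariant monomials of weight at most $2$ are the $z_j^2$ and the $u_j$. We have just found the coefficients of the $z_j^2$. To find those of the $u_j$, restrict to $t=z=0$. This is the fixed locus of $\Gamma$, so it contains the locus of chains glued at points of order two, and equals it by a comparison of dimensions. There $\rho_i$ depends only on $E_i$. So only $u_i$ occurs, and it remains to see that $\rho_i$ has non-zero derivative modulo $p$.

After extending $k$, write a non-trivial first-order deformation of $E$ as $y^2=x(x-1)(x-a)$, with $P_i=(0,0)$. Put $\alpha=dx/y$. The line spanned by $\eta_i$ is spanned by $(x-x_0)\alpha$, where $x_0$ is a function of $a$ vanishing at the closed point, and $\rho_i$ is a unit times $x_0$. The Gauss--Manin connection of the Legendre family is given by
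\[
2a(1-a)\nabla_a\alpha=a\alpha-x\alpha,\qquad 2(1-a)\nabla_a(x\alpha)=\alpha-x\alpha .
\]
Since the line is horizontal, the coefficient of $\alpha$ in $\nabla_a(x\alpha-x_0\alpha)$ vanishes at the closed point. Thus $dx_0/da=1/(2(1-a))\neq0$ there.
\end{proof}

\subsection{Smoothing the Chain}
Let $\Pent\subset\Sym$ be the space of matrices with $X_{ij}=0$ for $|i-j|>2$. Its dimension is $3g-3$.

Suppose that $T\in\Sym$ is tridiagonal, that every $T_{i,i+1}$ is non-zero, and that $\varphi_T$ is nilpotent. The first basis vector is cyclic for $\varphi_T$, so $L_i=\ker\varphi_T^i=\operatorname{im}\varphi_T^{g-i}$ is a complete flag. It is self-dual because $\varphi_T$ is self-adjoint. Let $\fn$ be the space attached to this flag; it contains $T$.

\begin{definition}\label{Dadmissible}
Such a matrix $T$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item $\fn+\Pent=\Sym$, or equivalently $\dim(\fn\cap\Pent)=d(g)$; and
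\item either $T_{ii}\ne0$ for all $2\le i\le g-1$, or some $X\in\fn\cap\Pent$ has $X_{i-1,i+1}\neq0$ for all $2\le i\le g-1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Psmoothing}
Suppose that an admissible matrix $T$ exists. Let $k'=k$ if $2P\neq O$, and $k'=\FF_{p^4}$ if $2P=O$. Let $S=k'[[\varepsilon,y_1,\dots,y_{d(g)-1}]]$. Then there is a local homomorphism $R\to S$ such that:
\begin{enumerate}[(i)]
\item the resulting deformation of $C_0$ has smooth supersingular generic fiber;
\item the differentials of the images of $u,t,z$ span the continuous differentials of $S$ over its fraction field;
\item if $2P=O$, it carries the action of $(-1,\dots,-1)\in\Gamma$ to the substitution $\varepsilon\mapsto-\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\delta=\varepsilon$ if $2P\ne O$, and $\delta=\varepsilon^2$ if $2P=O$. Let $Y$ be an unknown symmetric tridiagonal matrix with $Y_{12}=0$, and let $\zeta_2,\dots,\zeta_{g-1}$ be further unknowns. There are $3g-4$ unknowns in all. In $R/pR$, substitute
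\begin{equation}\label{Esubstitute}
u_i=\delta T_{ii}+\delta^3Y_{ii},\qquad t_i=\delta T_{i,i+1}+\delta^3Y_{i,i+1},\qquad z_i=\varepsilon\zeta_i .
\end{equation}
When $2P=O$, the element $(-1,\dots,-1)$ fixes $A$ and the $b_i$, and negates the $z_i$. So in both cases the $b_i$ and all elements of $A$ become elements of $k[Y,\zeta][[\delta]]$.

By Proposition~\ref{Pexpansion}, $b_i=\delta\beta_i(\zeta_i)+O(\delta^2)$. Here $\beta_i$ is a polynomial of degree one if $2P\neq O$, and $\beta_i(\zeta_i)=\kappa_i\zeta_i^2+\kappa_i'T_{ii}$ if $2P=O$. By \eqref{Eexpansion},
\[
\tau=\delta T+\delta^3X(Y,\zeta)+O(\delta^4),
\]
where $X(Y,\zeta)$ is the pentadiagonal matrix with tridiagonal part $Y$ and with entries
\[
X_{i-1,i+1}=T_{i-1,i}\,T_{i,i+1}\,\beta_i(\zeta_i).
\]
Take the series $f_a$ of Proposition~\ref{Pbranch} for the flag of $T$. Since $\ell_a(T)=0$,
\begin{equation}\label{Esystem}
\delta^{-3}f_a=\ell_a\big(X(Y,\zeta)\big)+O(\delta).
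\end{equation}

We claim that there is a $k'$-point $(Y^0,\zeta^0)$ such that $X^0=X(Y^0,\zeta^0)$ lies in $\fn$ and $\beta_i'(\zeta_i^0)\neq0$ for all $i$. If $2P\neq O$, solve $X(Y,\zeta)=0$. If $2P=O$, we need a matrix $X^0\in\fn\cap\Pent$ with $X^0_{12}=0$ such that
\[
X^0_{i-1,i+1}\neq\kappa_i'\,T_{i-1,i}\,T_{ii}\,T_{i,i+1}\qquad(2\le i\le g-1);
\]
then each $\zeta_i^0$ is a square root of an element of $k^\times$. In the first case of Definition~\ref{Dadmissible}(ii), take $X^0=0$. In the second, subtract a multiple of $T$ from the given $X$ to make $X_{12}=0$, and multiply by a scalar. At most $g-2\le 6$ scalars are excluded, and $\#k\ge9$. This proves the claim.

At this point, $(Y,\zeta)\mapsto X(Y,\zeta)$ is an \'etale map to the hyperplane $X_{12}=0$ of $\Pent$. That hyperplane is complementary to $T$, so by Definition~\ref{Dadmissible}(i) the $\ell_a$ are independent on it. By the formal implicit function theorem, the zero locus of the series \eqref{Esystem} at $(Y^0,\zeta^0)$ is formally smooth over $k'[[\delta]]$, of relative dimension $3g-4-c(g)=d(g)-1$. Write its ring as $k'[[\delta,y]]\subset S$. Then \eqref{Esubstitute} defines the map $R\to S$, and (iii) is immediate.

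The image of $s_i$ is a unit times $\delta$, so the generic fiber is smooth. It is supersingular by Proposition~\ref{Pbranch}. Finally, $t_1=\delta T_{12}$ and $p$ is odd, so the span in (ii) contains $d\varepsilon$. By \eqref{Esubstitute} it then contains the differentials of $Y$ and $\zeta$, which proves (ii).
\end{proof}

\section{Explicit Admissible Matrices}\label{Smatrices}

\begin{proposition}\label{Pmatrices}
An admissible matrix exists for every odd prime $p$ and every $3\le g\le8$.
\end{proposition}

The proof occupies this section. Instead of fixing the Hermitian form and searching for a nilpotent map, we fix the map and vary the form.

\subsection{Constructing Matrices from Moments}
Choose $m_0,\dots,m_{g-1}\in k$, with $m_j\in\FF_p$ for even $j$, and put $m_j=0$ for $j\ge g$. Let $V$ have basis $v_0,\dots,v_{g-1}$, and put $v_j=0$ for $j\geq g$. Define a conjugate-linear map $\varphi$ and a Hermitian form $h$, linear in the first variable, by
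\begin{equation}\label{Egram}
\varphi v_a=v_{a+1},\qquad h(v_a,v_b)=\begin{cases}m_{a+b}&\text{if $b$ is even},\\ \bar m_{a+b}&\text{if $b$ is odd}.\end{cases}
\end{equation}
Then $\varphi$ is nilpotent and self-adjoint.

Let $V_i$ be the span of $v_0,\dots,v_{i-1}$. Suppose that $h$ is non-degenerate on each $V_i$, that is, the leading principal minors of the Gram matrix are non-zero. Then there is an orthogonal basis $w_1,\dots,w_g$ with $w_i\in V_i$. As the norm $k^\times\to\FF_p^\times$ is surjective, it can be rescaled to an orthonormal basis. In that basis, $\varphi$ has a symmetric tridiagonal matrix $T$ with all $T_{i,i+1}\neq0$. Also $T_{ii}\ne0$ if and only if $h(\varphi w_i,w_i)\neq0$.

A self-adjoint map $\psi$ is pentadiagonal when $\psi(V_i)\subset V_{i+2}$ for all $i$. It lies in $\fn$ when each $\psi v_a$ is in the span of the $v_j$ with $j>a$. So the elements of $\fn\cap\Pent$ are the self-adjoint maps of the form
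\[
\psi v_a=\alpha_av_{a+1}+\gamma_av_{a+2},
\]
with unknowns $\alpha_0,\dots,\alpha_{g-2}$ and $\gamma_0,\dots,\gamma_{g-3}$. Self-adjointness is the linear system
\begin{equation}\label{Elinear}
\alpha_ah(v_{a+1},v_b)+\gamma_ah(v_{a+2},v_b)=\alpha_bh(v_{b+1},v_a)+\gamma_bh(v_{b+2},v_a),
\end{equation}
for $a<b$ with $a+b\le g-2$. Definition~\ref{Dadmissible}(i) asks that its solution space have dimension $d(g)$.

\subsection{Genus Three to Seven}
When all the $m_j$ lie in $\FF_p$, equation \eqref{Elinear} reads
\[
(\alpha_a-\alpha_b)\,m_{a+b+1}+(\gamma_a-\gamma_b)\,m_{a+b+2}=0 .
\]
It has the solution with all $\alpha_a=0$ and all $\gamma_a=1$, so Definition~\ref{Dadmissible}(ii) holds. Table~\ref{Tmoments} gives a choice of moments for each $g\le7$. The minors are non-zero for every odd $p$, and the solution spaces have dimensions $2,3,3,3,2$, as required.

\begin{table}[htb]
\begin{tabular}{|c|l|l|l|}
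\hline
$g$ & $m_0,\dots,m_{g-1}$ & leading minors & solutions of \eqref{Elinear}\\
\hline
$3$ & $1,0,1$ & $1,1,-1$ & $\alpha_0=\alpha_1$\\
$4$ & $1,1,0,1$ & $1,-1,-1,1$ & $\alpha_0=\alpha_2$, $\gamma_0=\gamma_1$\\
$5$ & $2,0,1,0,1$ & $2,2,1,-1,1$ & $\alpha_a$ constant, $\gamma_0=\gamma_2$\\
$6$ & $1,-1,0,1,0,1$ & $1,-1,-1,4,1,-1$ & $\alpha_a=\alpha_{a+2}$, $\gamma_a$ constant\\
$7$ & $-1,1,0,-1,0,1,1$ & $-1,-1,1,1,2,-1,-1$ & $\alpha_a$ constant, $\gamma_a$ constant\\
\hline
\end{tabular}
\medskip
\caption{Moments giving admissible matrices for all odd $p$}\label{Tmoments}
\end{table}

For $g\le6$, each equation simply equates two unknowns. For $g=7$, the equations with $a+b=5,3,2,1$ give, in turn,
\[
\alpha_0=\alpha_5,\ \alpha_1=\alpha_4,\ \alpha_2=\alpha_3;\qquad \gamma_0=\gamma_3,\ \gamma_1=\gamma_2;\qquad \alpha_0=\alpha_2;\qquad \gamma_0=\gamma_1 .
\]
The pair $(1,3)$ then gives $\alpha_1=\alpha_3$, and the pair $(0,4)$ gives $\gamma_4=\gamma_0$.

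\subsection{Genus Eight}
Moments in $\FF_p$ always give at least two independent solutions, while $d(8)=1$. So here we need moments outside $\FF_p$.

Choose a non-square $\nu\in\FF_p$ with $\nu^3\neq-3$. For $p=3,5,7$, take $\nu=2,2,3$; for $p\ge11$ there are at least five non-squares to choose from. Let $\theta\in k$ satisfy $\theta^2=\nu$, so that $\bar\theta=-\theta$. Put
\[
\mu=\frac\nu2-\frac\theta{2\nu},\qquad r=\frac{\mu\bar\mu}2=\frac{\nu^3-1}{8\nu}.
\]
Then $\mu\neq0$, so $r\in\FF_p^\times$. Also $\mu+\bar\mu=\nu$ and $\theta(\bar\mu-\mu)=1$. We take
\[
(m_0,\dots,m_7)=(-r^2/2,\ 0,\ r,\ \mu,\ 1,\ \theta,\ 0,\ 1).
\]

\begin{lemma}
The form $h$ is non-degenerate on each $V_i$, and $T_{ii}\neq0$ for $2\le i\le7$.
\end{lemma}

\begin{proof}
Put $w_1=v_0$, $w_2=v_1$, and
\[
w_3=v_2-\frac{\bar\mu}rv_1+\frac2rv_0,\qquad
w_4=v_3-\Big(\theta+\frac\mu r\Big)v_2+\frac{1+\theta\bar\mu}rv_1-\frac{2\theta}rv_0 .
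\]
Substituting into \eqref{Egram} shows that $w_i$ is orthogonal to $V_{i-1}$, and gives the following values.
\[
\begin{array}{c|cccc}
i&1&2&3&4\\ \hline
h(w_i,w_i)&-r^2/2&r&1&\nu\\
h(\varphi w_i,w_i)&0&\bar\mu&\theta&1+\nu\theta
\end{array}
\]
Apart from $h(\varphi w_1,w_1)$, these are all non-zero.

The other four vectors come from a symmetry. Let
\[
v'_0=\sum_{j=0}^7(-1)^jm_{7-j}v_j=v_0+\theta v_2-v_3+\mu v_4-rv_5+\frac{r^2}2v_7,\qquad v'_a=\varphi^av'_0.
\]
Substitution gives $h(v'_0,v_b)=0$ for $b<7$ and $h(v'_0,v_7)=1$. By self-adjointness, $h(v'_a,v_b)$ is $1$ if $a+b=7$ and $0$ otherwise. Hence $h(v'_j,v'_0)=(-1)^{j+1}\bar m_j$. Using self-adjointness again,
\[
h(v'_a,v'_b)=(-1)^{a+b+1}\,\overline{h(v_a,v_b)} .
\]
Let $\iota$ be the conjugate-linear map with $\iota v_a=(-1)^av'_a$. Then
\[
h(\iota x,\iota y)=-\overline{h(x,y)},\qquad \iota\varphi=-\varphi\iota,\qquad \iota(V_i)=V_{8-i}^\perp .
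\]
Put $w_{9-i}=\iota w_i$ for $1\le i\le4$. Then $w_1,\dots,w_8$ is an orthogonal basis of non-isotropic vectors whose first $i$ members span $V_i$, for every $i$. Moreover $h(\varphi w_{9-i},w_{9-i})$ is the conjugate of $h(\varphi w_i,w_i)$.
\end{proof}

It remains to solve \eqref{Elinear}. The equations with $a+b=6$ and $a+b=4$ say that $\alpha_a$ depends only on the parity of $a$. The equation with $a+b=2$ then gives $\gamma_0=\gamma_2$. Those with $a+b=5$ give $\gamma_0=\gamma_5$, $\gamma_1=\gamma_4$, and $\gamma_2=\gamma_3$. Those with $a+b=3$ give
\[
\alpha_0-\alpha_1=\theta(\gamma_0+\gamma_3)=\theta(\gamma_1+\gamma_2).
\]
So all the $\gamma_a$ are equal, and $\alpha_0-\alpha_1=2\theta\gamma_0$. The last equation is $r(\alpha_0-\alpha_1)+(\bar\mu-\mu)\gamma_0=0$. After multiplying by $\theta$, it becomes
\[
0=(2\nu r+1)\gamma_0=\frac{\nu^3+3}4\,\gamma_0 .
\]
Thus $\gamma_0=0$ and the solution space has dimension $1$. This completes the proof of Proposition~\ref{Pmatrices}.

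\section{From Supersingular Families to Maximal Curves}\label{Spoints}

\subsection{A Twisted Frobenius}

\begin{notation}
Let $M$ be the fine moduli scheme, over $\ZZ[1/2,\sqrt{-1}]$, of smooth curves $C$ of genus $g$ with a symplectic basis $\alpha$ of $\Jac(C)[4]$. It is quasi-projective. Let $\sigma$ be its involution $(C,\alpha)\mapsto(C,-\alpha)$. Fix a square root of $-1$ in $k$.

Let $q=p^{2n}$. Let $\Phi$ be the permutation of $M(\overline{\FF}_p)$ given by the $q$-power Frobenius if $-p^n\equiv1\bmod4$, and by its composition with $\sigma$ if $-p^n\equiv-1\bmod 4$.
\end{notation}

\begin{lemma}\label{Lmaximal}
If $(C,\alpha)$ is fixed by $\Phi$ and $C$ is supersingular, then $C$ has a maximal model over $\FF_q$.
\end{lemma}

\begin{proof}
By descent, $C$ has a model over $\FF_q$ whose Frobenius endomorphism $\Fr$ acts on $\Jac(C)[4]$ as $-p^n$. This endomorphism is semisimple, and its eigenvalues are $p^n$ times roots of unity. So $-\Fr/p^n$ is an automorphism of finite order of the $2$-adic Tate module which is congruent to $1$ modulo $4$. By Minkowski's lemma, it is the identity.
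\end{proof}

\begin{proposition}\label{Pstable}
For every $n\ge1$, the supersingular locus of $M$ over $\overline{\FF}_p$ contains an irreducible closed subvariety $Z$ with $\dim Z\ge d(g)$ and $\Phi(Z)=Z$.
\end{proposition}

\begin{proof}
Choose $P$ with $2P\ne O$ if $n$ is odd, and with $2P=O$ if $n$ is even. Propositions~\ref{Psmoothing} and~\ref{Pmatrices} give a curve $C$ over $k'[[\varepsilon,y]]$, where $k'\subset\FF_q$. Over $\bar S=\overline{\FF}_p[[\varepsilon,y]]$, a symplectic basis of $E^g[4]$ extends uniquely to a symplectic basis $\alpha$ of $\Jac(C)[4]$. Let $Z$ be the closure of the moduli point of the generic fiber of $(C,\alpha)$. It is irreducible, and it is supersingular because the supersingular locus is closed.

Local coordinates on an \'etale chart of $\overline{\cM}_g$ at $C_0$ generate the same continuous differentials as $u,t,z$. By Proposition~\ref{Psmoothing}(ii), their images in $\bar S$ generate a field of transcendence degree at least $d(g)$. So $\dim Z\ge d(g)$.

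Raising the coefficients in $\bar S$ to the $q$th power preserves $C$. It multiplies $\alpha$ by $(-p)^n$, since it does so on $E^g[4]$. If $n$ is odd, this shows that $\Phi(Z)=Z$. If $n$ is even, it shows that $Z$ is stable under the $q$-power Frobenius. In that case, Proposition~\ref{Psmoothing}(iii) shows that $\varepsilon\mapsto-\varepsilon$ carries $(C,\alpha)$ to $(C,-\alpha)$. So $\sigma(Z)=Z$, and again $\Phi(Z)=Z$.
\end{proof}

\subsection{The Degree of the Supersingular Locus}
Once and for all, cover $M$ by finitely many $\sigma$-stable affine open sets. For each such set $U$, fix a closed embedding $U\subset\mathbf A^N$ under which $\sigma$ acts linearly. In what follows, the constants $C_1,C_2,\dots$ depend only on these choices, and not on $p$ or $n$.

\begin{lemma}\label{Ldegree}
The degrees of the irreducible components of the supersingular locus of $U$ over $\overline{\FF}_p$ have sum at most $p^{C_1}$.
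\end{lemma}

\begin{proof}
Let $a=4g^2$ and $b=2g^2-g$. We first show that an abelian variety $\mathcal J$ of dimension $g$ is supersingular if and only if $\mathcal J[p^b]\subset\ker F^a$, where $F$ is the relative Frobenius. The inclusion forces all slopes to be at least $b/a=1/2-1/(4g)$, whereas a slope less than $1/2$ has denominator at most $g$, so is at most $1/2-1/(2g)$. Conversely, the Dieudonn\'e module $D$ of a supersingular $\mathcal J$ satisfies $p^gD'\subset D\subset D'$ for a lattice $D'$ with $F^2D'=pD'$ \cite[Section 1.8]{LO}. Then $F^aD\subset p^bD$.

Now let $\mathcal J$ be the universal Jacobian over $U$. As it is projective over an affine base, the zero section has an affine neighborhood $\mathcal V$. Embed $\mathcal V$ in $\mathbf A^m_U$ with the zero section at the origin. Near the zero section of $\mathcal V\times_U\mathcal V$, addition is given by rational functions whose denominator equals $1$ at the origin. Expand them as power series. The coefficients of the terms of degree $j$ are polynomials of degree at most $C_2j$ in the coordinates of $U$. By induction on $l$, the corresponding bound for the series $[l](x)$ giving multiplication by $l$ is $C_2lj$.

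At a point of $U(\overline{\FF}_p)$, the coordinate ring of $\mathcal J[p^b]\cap\ker F^a$ is the quotient of
\[
\overline{\FF}_p[x_1,\dots,x_m]/(x_1^{p^a},\dots,x_m^{p^a})
\]
by the equations of $\mathcal V$ and the components of $[p^b](x)$. It is the cokernel of a matrix with $p^{am}$ rows, whose entries are polynomials of degree at most $p^{C_3}$ in the coordinates of $U$. The point is supersingular exactly when this cokernel has dimension at least $p^{2gb}$. Taking minors, the supersingular locus is the zero set in $\mathbf A^N$ of polynomials of degree at most $p^{C_4}$. By B\'ezout's inequality, we may take $C_1=NC_4$.
\end{proof}

We use the following form of the Lang--Weil estimate \cite[Theorem 7.1]{CM}. If $X\subset\mathbf A^N$ is a geometrically irreducible closed subvariety over $\FF_q$, of dimension $e>0$ and degree $\Delta$, and if $q>2(e+1)\Delta^2$, then
\begin{equation}\label{ELW}
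|\#X(\FF_q)-q^e|\le(\Delta-1)(\Delta-2)\,q^{e-1/2}+5\Delta^{13/3}q^{e-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Take $Z$ from Proposition~\ref{Pstable}. Choose a chart $U$ which meets it, and replace $Z$ by $Z\cap U$. We enlarge $Z$ to a variety of controlled degree.

Let $X_0$ be the supersingular locus of $U$. Suppose $X_j$ is a $\Phi$-stable closed set containing $Z$. If exactly one irreducible component of $X_j$ contains $Z$, call it $X$ and stop. Otherwise, let $X_{j+1}$ be the union of the pairwise intersections of the distinct components which contain $Z$. This set is $\Phi$-stable, contains $Z$, and has smaller dimension. By B\'ezout's inequality, the sum of the degrees of the components is at most squared. The process stops after at most $N$ steps. By Lemma~\ref{Ldegree}, it yields an irreducible, $\Phi$-stable, supersingular variety $X\supset Z$ of degree at most $p^{2^NC_1}$.

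Since $\sigma$ is linear, Hilbert's Theorem 90 gives a linear change of coordinates over $\overline{\FF}_p$ which turns $\Phi$ into the usual $q$-power Frobenius of $\mathbf A^N$. In these coordinates, $X$ is a geometrically irreducible variety over $\FF_q$, of dimension $e\geq d(g)\geq 1$. Because $q=p^{2n}$, the estimate \eqref{ELW} gives a constant $n_0$, independent of $p$, such that $\Phi$ has at least $q^{d(g)}/2$ fixed points on $X$ whenever $n\ge n_0$.

By Lemma~\ref{Lmaximal}, each fixed point gives a maximal curve over $\FF_q$. Each geometric isomorphism class arises from at most $\#\mathrm{Sp}_{2g}(\ZZ/4\ZZ)$ of them. As there are only six values of $g$, the constants can be taken independent of $g$.
\end{proof}

Corollary~\ref{Cmain} is the case $n=n_0$ of the theorem.

\begin{remark}
The lower bound $q+1-2g\sqrt q$ is attained in the same range, except possibly when $p=3$ and $n$ is odd. For this, replace $\Phi$ by $\sigma\Phi$. When $n$ is even, $Z$ is stable under both. When $n$ is odd, replace $E$ by its quadratic twist over $k$. The group of $k$-points of the twist is its $(p-1)$-torsion, which contains a point with $2P\neq O$ if $p\ge5$.
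\end{remark}

\section{Rationale for the Range of the Theorem}\label{Srationale}

For $g\ge9$ there are no admissible matrices, because $\dim\fn+\dim\Pent<\dim\Sym$. The same inequality shows that the Torelli locus cannot be transverse to any branch of the supersingular locus. So Theorem~\ref{Tmain} reaches the last genus accessible to a transversality argument of this kind. This does not show that its conclusion fails for $g\ge9$, and we do not know whether it does.

Some condition on $n$ is necessary. By Ihara's bound, a maximal curve over $\FF_q$ has $g\le(q-\sqrt q)/2$, so for example there is none of genus $4$ over $\FF_9$; see \cite{Ser}. For large $p$, the case $n=1$ is a different kind of problem. A maximal curve over $\FF_{p^2}$ is superspecial, and superspecial curves do not move in families. Our varieties have degree bounded only by a power of $p$, so \eqref{ELW} gives no information about their $\FF_{p^2}$-points.

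\end{document}
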